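\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\setlist[enumerate,1]{label=(\alph*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fp}{\mathfrak{p}}
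\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\MCM}{MCM}
\DeclareMathOperator{\lat}{lat}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Spec}{Spec}

\title[The tame--wild dichotomy in arbitrary dimension]{The tame--wild dichotomy for Cohen--Macaulay modules in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 16G60, 13C14; Secondary 16G50, 18G80, 14B05}
\keywords{Tame, wild, Cohen--Macaulay module, singularity category, monomorphism category.}

\begin{document}

\begin{abstract}
Drozd proved that a finite-dimensional algebra is tame or wild, and Drozd and Greuel did the same for Cohen--Macaulay modules over curve singularities. We prove such a dichotomy for orders of any dimension over an uncountable algebraically closed field of characteristic zero: one two-parameter family of indecomposable lattices forces wildness. The same holds within subcategories such as monomorphism categories, and hence for $N$-singularity categories. As applications, we prove the wildness conjecture of Drozd, Greuel and Kashuba and determine the representation type of all complex Gorenstein isolated singularities of dimension at least two.
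\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Buchweitz \cite{Buc21} identified the singularity category of a Gorenstein ring $R$ with the stable category of the category $\MCM(R)$ of maximal Cohen--Macaulay modules. Frank and Schulze \cite[Thm.~A]{FS24} extended this to $N$-complexes over exact categories. In particular, the $N$-singularity category of $R$ is the stable category of $\Mor^{\mathrm m}_{N-2}(\MCM(R))$, whose objects are chains of $N-2$ admissible monics. These equivalences lead to the question of when the objects in question can be classified.

\smallskip

For modules over a finite-dimensional algebra, the answer is Drozd's theorem \cite{Dro80,CB88}. Either the indecomposables occur in families with at most one parameter, or their classification contains that of the modules over every finitely generated algebra. The two cases are called \emph{tame} and \emph{wild}. In 1992, Drozd and Greuel \cite{DG92} proved the dichotomy for Cohen--Macaulay modules in dimension one. These proofs reduce to representations of free triangular bocses. To our knowledge, neither such a reduction nor the dichotomy has been available in higher dimension.

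\smallskip

This article proves the dichotomy in all dimensions. Let $k$ be an uncountable algebraically closed field of characteristic zero, and let $\Gamma$ be a module-finite algebra over $P=k[[x_1,\dots,x_d]]$, where $d\ge0$. A \emph{lattice} is a $\Gamma$-module which is free of finite rank over $P$. A family of lattices is \emph{effective} if no isomorphism class occurs in it uncountably often. We work with \emph{closed} categories of lattices, see Definition~\ref{dfn:closed}. Examples are the category of all lattices, $\MCM(R)$, the monomorphism categories above, and the Gorenstein projective modules over any finite-dimensional algebra. Our main result is

\begin{thmA}\label{thmA}
For a closed category $\X$ of lattices, the following conditions are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $\X$ is wild.
\item $\X$ contains an effective family of indecomposable lattices of dimension at least two.
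\item $\X$ contains an effective family of lattices whose dimension exceeds their rank.
\end{enumerate}
\end{thmA}

We call $\X$ \emph{tame} if (2) fails, so that $\X$ is either tame or wild, but not both. Tameness is thus a bound on the number of parameters. We do not claim that finitely many curves suffice in each rank. Nor need the curves be rational, as simple elliptic singularities show \cite{Kah89}. No hypothesis on the singular locus of $\Gamma$ is made.

\smallskip

The proof uses neither bocses nor Drozd's theorem. We enlarge the category of lattices by allowing differential operators in one parameter as morphisms, and we show that a natural quotient of the enlarged category is semisimple unless $\X$ is wild. Semisimplicity then rules out a second parameter. This is inspired by Crawley-Boevey's generic modules \cite{CB91}.

\smallskip

Theorem~\ref{thmA} reduces wildness to counting parameters. In this way we obtain

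\begin{thmA}\label{thmB}
Let $R$ be a complete Cohen--Macaulay local $\CC$-algebra with residue field $\CC$. Then $\MCM(R)$ is wild in each of the following cases:
\begin{enumerate}
\item $R$ is a normal surface singularity which is not log canonical.
\item $R$ is an isolated hypersurface singularity of dimension at least two which is neither simple nor of type $T_{pqr}$.
\item The singular locus of $R$ has dimension at least two.
\item $R$ is Gorenstein of dimension at least three and not a hypersurface.
\end{enumerate}
\end{thmA}

Here $T_{pqr}$ denotes the isolated singularities $x^p+y^q+z^r+\lambda xyz+(\text{squares})$ with $\frac1p+\frac1q+\frac1r\le1$. Cases (a), (b) and (c) were conjectured by Drozd, Greuel and Kashuba \cite[\S8]{DGK03}; plane curves are treated in \cite{DG93}.

\smallskip

Theorem~\ref{thmB} has several predecessors. Minimally elliptic singularities are treated in \cite{DGK03}. Fern\'andez de Bobadilla and Romano Vel\'azquez \cite{FR} construct families of arbitrarily large dimension on Gorenstein surface singularities which are not log canonical. Crabbe and Leuschke \cite{CL11} prove wildness for hypersurfaces of multiplicity at least four in at least three variables. Faenzi and Pons-Llopis \cite{FP21} settle the graded problem for projective ACM varieties.

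\smallskip

Simple singularities have finite type \cite{Kno87,BGS87}. Simple elliptic singularities, cusps and the hypersurfaces $T_{pqr}$ are tame of infinite type \cite{Kah89,DGK03}. Together with Theorem~\ref{thmB}, this gives a complete list.

\begin{thmA}\label{thmC}
Let $R$ be a complete complex Gorenstein isolated singularity of dimension at least two, not regular. Then $\MCM(R)$ is
\begin{enumerate}
\item of finite type if $R$ is a simple hypersurface singularity,
\item tame of infinite type if $R$ is a hypersurface $T_{pqr}$, or a simple elliptic or cusp surface singularity,
\item wild otherwise.
\end{enumerate}
\end{thmA}

Theorem~\ref{thmA} is proved in Subsection~\ref{sub:dichotomy}. Theorem~\ref{thmB} combines Propositions~\ref{prp:gor}, \ref{prp:noniso}, \ref{prp:surf} and~\ref{prp:hyp}. For the $N$-singularity categories with $N\geq3$, see also Corollary~\ref{cor:N}.

\section{Preliminaries}

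We keep $k$, $P$ and $\Gamma$ as in the introduction. We write $\m$ for the maximal ideal of $P$, and $\lat\Gamma$ for the category of lattices. The rank $\rk X$ of a lattice $X$ is its rank over $P$, and $\bar X:=X/\m X$. The ring $\End_\Gamma(X)$ is semiperfect, and its radical acts nilpotently on $\bar X$. In particular, $\lat\Gamma$ is a Krull--Schmidt category.

\subsection{Closed categories and families}

In this subsection, we fix the terminology of Theorem~\ref{thmA}.

\smallskip

Only countably many scalars are needed to define $\Gamma$. So $\Gamma=\Gamma_0\otimes_{P_0}P$, where $P_0=k_0[[x_1,\dots,x_d]]$ for a countable algebraically closed subfield $k_0\subseteq k$. We enlarge $k_0$ whenever countably many further objects should be defined over it. For fields $F\subseteq F'$, the ring $F'[[x]]$ is flat over $F[[x]]$. Hence $\Hom$ and $\Ext$ of finitely generated modules commute with field extensions.

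\begin{dfn}\label{dfn:closed}
A full additive subcategory $\X\subseteq\lat\Gamma$ is \textbf{closed} if, for some choice of $k_0$, it contains every lattice which is a direct summand of an object of $\X$ as a $\Gamma_0$-module. This property persists when $k_0$ is enlarged.
\end{dfn}

\begin{exa}\label{exa:closed}
The lattices annihilated by a set of additive functors on $\Gamma_0$-modules form a closed category. This covers the following cases:
\begin{enumerate}[leftmargin=*]
\item If $R$ is a complete Cohen--Macaulay local $k$-algebra with Noether normalization $P$, then $\MCM(R)=\lat R$.
\item The category $\Mor^{\mathrm m}_{N-2}(\MCM(R))$ consists of those lattices $X^1\to\dots\to X^{N-1}$ over a triangular matrix algebra for which all maps $\bar X^i\to\bar X^{i+1}$ are injective.
\item Let $d=0$ and $\omega=\Hom_k(\Gamma,k)$. Then $X$ is Gorenstein projective if and only if $\Tor_{>0}(\omega,X)=0=\Ext^{>0}(\omega,\omega\otimes X)$ and $X\to\Hom(\omega,\omega\otimes X)$ is bijective. These conditions can be tested over $\Gamma_0$.
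\end{enumerate}
\end{exa}

\begin{dfn}
A \textbf{family} of lattices over an irreducible affine variety $B=\Spec\Lambda$ is a $P$-algebra homomorphism $\Gamma\to M_r(\Lambda[[x]])$. Its \textbf{dimension} is $\dim B$, and each $p\in B(k)$ gives a member $Z_p\in\lat\Gamma$. The family is \textbf{effective} if $\{q\mid Z_q\cong Z_p\}$ is at most countable for all $p$.
\end{dfn}

\begin{dfn}
A \textbf{representation embedding} is an exact $k$-linear functor which preserves indecomposability and reflects isomorphism classes. We call $\X$ \textbf{wild} if the finite-dimensional modules over every finitely generated $k$-algebra admit a representation embedding into $\X$.
\end{dfn}

As usual, it suffices to embed the representations of one wild quiver. We shall use the star with five arrows.

\begin{lem}\label{lem:wild-families}
If $\X$ is wild, then it contains effective families of indecomposables for which the ratio of dimension to rank is arbitrarily large.
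\end{lem}

\begin{proof}
Let $A$ be the Kronecker algebra with three arrows, and let $M\otimes_A-$ be a representation embedding into $\X$. Exact sequences of lattices split over $P$, so $\bar M$ is a projective $A$-module. Hence $M\cong\bar M\otimes_kP$ over $A\otimes_kP$, and $\Gamma$ acts by power series with coefficients in $\End_A(\bar M)$. Thus the functor maps families to families. Apply it to the triples of $m\times m$ matrices $(1,\operatorname{diag}(1,\dots,m),b)$, where the first row of $b$ consists of ones. These are indecomposable and pairwise non-isomorphic, and they depend on $m^2-m$ parameters.
\end{proof}

\subsection{Kodaira--Spencer classes}

In this subsection, we measure the number of parameters on which a single lattice depends. Derivations of $k$ act on power series coefficientwise.

\begin{con}\label{con:KS}
Let $X=P^r$ be a lattice with action $\rho\colon\Gamma_0\to M_r(P)$, and let $\partial$ be a $k_0$-derivation of $k$. Let $X^\partial$ be the lattice $X\oplus X$ with action
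\[\gamma\cdot(v,w)=\bigl(\rho(\gamma)v,\ \partial(\rho(\gamma))v+\rho(\gamma)w\bigr).\]
It is the base change of $X$ along $1+\eps\partial\colon k\to k[\eps]/(\eps^2)$. We denote the class of
\[0\longrightarrow X\overset{\iota}{\longrightarrow}X^\partial\longrightarrow X\longrightarrow0\]
by $\kappa_X(\partial)\in\Ext^1_\Gamma(X,X)$. It is $k$-linear in $\partial$ and compatible with direct sums. It vanishes if and only if $\partial+a$ commutes with $\Gamma_0$ for some $P$-linear $a$. The map $v\mapsto(v,\partial v)$ is a $\Gamma_0$-linear section. So closed categories are stable under $X\mapsto X^\partial$.
\end{con}

\begin{ntn}
Choose a transcendence basis $T$ of $k$ over $k_0$. The partial derivatives $\partial_t$, for $t\in T$, are commuting derivations of $k$. We write $\mu(X)$ for the dimension of the $k$-span of all $\kappa_X(\partial_t)$. Then $\mu(X\oplus Y)\le\mu(X)+\mu(Y)$.
\end{ntn}

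\begin{lem}\label{lem:effective}
An effective family of dimension $n$ has a member $X$ with $\mu(X)\ge n$, for suitable $k_0$ and $T$.
\end{lem}

\begin{proof}
Let the family be defined over $k_0$. Choose a point $p$ which is generic over $k_0$, and let $T$ contain a transcendence basis $t_1,\dots,t_n$ of $k_0(p)$. Set $X=Z_p$, and suppose that $\kappa_X(\partial)=0$ for a non-zero linear combination $\partial$ of the $\partial_{t_i}$. Then some $\nabla=\partial+a$ commutes with $\Gamma_0$. Choose a countable $\partial$-stable field $F\subseteq k$ containing $k_0(p)$ and the coefficients of $a$.

Write $e^{\Delta\nabla}=g\,e^{\Delta\partial}$, where $\Delta$ is a variable. The matrix $g$ is an isomorphism over $F((\Delta))$ from $Z_{\tau(p)}$ to $Z_p$, where $\tau=e^{\Delta\partial}\colon F\to F[[\Delta]]$. Some $\tau(t_i)$ is a non-constant series, hence transcendental over $F$. Consider the countable field generated by $F$, $\tau(F)$ and the coefficients of $g^{\pm1}$. It has $F$-embeddings into $k$ sending $\tau(t_i)$ to any element transcendental over $F$. They give uncountably many points $q$ with $Z_q\cong Z_p$, a contradiction.
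\end{proof}

\section{Differential morphisms}

In this section, we fix $t\in T$ and set $\partial=\partial_t$. We write $k'$ for the field of constants of $\partial$. It is algebraically closed, and $k$ is algebraic over $k'(t)$. We introduce a category $\D$ with the same objects as $\lat\Gamma$ and study its endomorphism rings.

\subsection{The divisible ideal}

For free $P$-modules $X,Y$ of finite rank, let $\Diff(X,Y)$ consist of the operators $\sum_{i\ge0}a_i\partial^i$, where $a_i\in\Hom_P(X,Y)$ tends to zero $\m$-adically. This space does not depend on the bases used to define $\partial$. It is complete, and such operators can be composed. We set
\[u(s):=st-ts .\]
Then $u$ is a derivation, $u(a\partial^i)=ia\partial^{i-1}$, and $\ker u=\Hom_P(X,Y)$. The Leibniz rule gives
\begin{equation}\label{eq:taylor}
sa=\sum_{i\ge0}\frac1{i!}\,\partial^i(a)\,u^i(s)\qquad\text{for }a\in k .
\end{equation}

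\begin{dfn}
For lattices $X,Y$, let $\D(X,Y)\subseteq\Diff(X,Y)$ consist of the $\Gamma_0$-linear operators. We write $\D_n(X,Y)$ for its image in the space of maps $X/\m^nX\to Y/\m^nY$, and set
\[\J_n(X,Y):=\bigcap_{i\geq 0}u^i\D_n(X,Y),\qquad \J(X,Y):=\varprojlim\J_n(X,Y)\subseteq\varprojlim\D_n(X,Y)=\D(X,Y).\]
We abbreviate $\D(X)=\D(X,X)$, and so on. A lattice is \textbf{constant} if $\kappa_X(\partial)=0$.
\end{dfn}

The kernel of $u$ on $\D(X,Y)$ is $\Hom_\Gamma(X,Y)$.

\begin{lem}\label{lem:J}\
\begin{enumerate}
\item $\D_n(X,Y)/\J_n(X,Y)$ has finite dimension as a left vector space over $k$.
\item $\J(X,Y)\to\J_n(X,Y)$ is surjective, and $u\J(X,Y)=\J(X,Y)$.
\item $\J$ is an ideal of $\D$, and it contains the identity of every constant lattice.
\end{enumerate}
\end{lem}

\begin{proof}
On $\D_n(X,Y)$, the operator $u$ is $k$-linear and locally nilpotent with finite-dimensional kernel. So $\D_n(X,Y)$ is an Artinian $k[u]$-module. Its maximal divisible submodule is $\J_n(X,Y)$, and it has finite codimension. This proves (a) and shows that $\J_{n+1}\to\J_n$ is surjective. For $s\in\J$, the solutions of $u(s')=s$ in the $\J_n$ form an inverse system of non-empty finite-dimensional affine spaces. Its limit is non-empty, which proves (b).

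Let $b$ be a morphism of $\D_n$ with $u^j(b)=0$. We show $\J_nb\subseteq\J_n$ by induction on $j$. The identity $u(s)b=u(sb)-s\,u(b)$ gives $\J_nb\subseteq u(\J_nb)+\J_n$. So $\J_nb+\J_n$ is divisible, as required. The other side is analogous. If $X$ is constant, there is an $s=\partial+a\in\D(X)$, and $1=u^i(s^i/i!)$ for all $i$.
\end{proof}

\subsection{The radical}

In this subsection, we show that $\D(X)$ behaves like the endomorphism ring of a module of finite length. The first step is a variant of the Harada--Sai lemma.

\begin{prp}\label{prp:HS}
If $X$ has no non-zero constant direct summand, then $\J(X)$ acts nilpotently on $\bar X$.
\end{prp}

\begin{proof}
For a $k'$-embedding $\sigma$ of $k$ into an algebraically closed field $\Omega$, let $X_\sigma$ be the base change of $X$. Call $\sigma_0,\dots,\sigma_\ell$ \emph{independent} if the $\sigma_i(t)$ are algebraically independent over $k'$. In this case, let $r_\ell$ be the maximal rank modulo $\m$ of a composition of homomorphisms
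\[X_{\sigma_\ell}\longrightarrow X_{\sigma_{\ell-1}}\longrightarrow\cdots\longrightarrow X_{\sigma_0}.\]
The tensor product over $k'$ of $\ell+1$ copies of $k$ is a domain, and independent embeddings map it injectively into $\Omega$. Since $\Hom$ commutes with field extensions, $r_\ell$ depends only on $\ell$. The sequence $(r_\ell)$ is non-increasing.

We claim that $r_\ell=0$ for large $\ell$. Otherwise, choose $\ell\geq1$ with $r_\ell=r_{2\ell}>0$. Arrange $3\ell$ independent embeddings in a cycle, and choose general homomorphisms between consecutive ones. Cutting the cycle into three arcs of length $\ell$ gives maps $a,b,c$. Modulo $\m$, each of $a,b,c,ba,cb,ac$ has rank $r_\ell$. So each of $a,b,c$ maps the image of the preceding map bijectively onto its own image. Hence $h=cba$ is an endomorphism of some $X_\sigma$ which is not nilpotent modulo $\m$. It factors through some $g\colon X_\sigma\to X_{\sigma'}$, where $\sigma,\sigma'$ are independent.

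Choose a derivation $D$ of $\Omega$ with $D\sigma=\sigma\partial$ and $D\sigma'=0$. Applying $D$ to the equation $g\,\sigma(\rho)=\sigma'(\rho)\,g$ shows that $g$, and hence $h$, annihilates the base change of $\kappa_X(\partial)$. By flat base change, the left annihilator of $\kappa_X(\partial)$ in $\End_\Gamma(X)$ is not contained in the radical. It therefore contains an idempotent $e\ne0$. Then $eX$ is constant, a contradiction.

Now let $s_0\in\J(X)$. By Lemma~\ref{lem:J}.(b), it is part of a sequence $(s_n)_{n\in\mathbb Z}$ in $\J(X)$ with $u(s_{n+1})=s_n$. Comparing coefficients gives $s_n=\sum_if_{n-i}\partial^i/i!$, with $P$-linear $f_j$ tending to zero for $j\to-\infty$. That is,
\[\sum_ns_n\Delta^n=f(\Delta)\,e^{\Delta\partial},\qquad f(\Delta)=\sum_jf_j\Delta^j\in M_r\bigl(k((\Delta))[[x]]\bigr).\]
The $\Gamma_0$-linearity of the $s_n$ says that $f$ is a homomorphism $X_\tau\to X$, where $\tau=e^{\Delta\partial}$. Multiply $\ell$ such series, in independent variables $\Delta_1,\dots,\Delta_\ell$. The result is $e^{(\Delta_1+\dots+\Delta_\ell)\partial}$, followed by a composition of homomorphisms along the embeddings $\sigma_i=e^{(\Delta_1+\dots+\Delta_i)\partial}$. These are independent. So if $r_\ell=0$, then all coefficients of the product vanish modulo $\m$. Thus $\J(X)^\ell$ annihilates $\bar X$.
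\end{proof}

\begin{ntn}
For $X$ as in Proposition~\ref{prp:HS}, let $\fr\subseteq\D(X)$ be the preimage of the radical of the Artinian ring $\D_1(X)/\J_1(X)$. It contains $\J(X)$ and acts nilpotently on $\bar X$, and $\D(X)/\fr$ is semisimple. Since $\D(X)$ is complete, $\fr$ is its Jacobson radical and idempotents lift modulo $\fr$.
\end{ntn}

\begin{lem}\label{lem:simple}
Let $B$ be a simple factor of $\D(X)/\fr$, with center $C$.
\begin{enumerate}
\item We have $B\cong M_n(C)$, and $t=t_s+J$ with $t_s\in C$ and $J$ nilpotent.
\item Every derivation $\delta$ of the ring $B$ satisfies $\delta(t)\in k+u(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
The simple ring $B\otimes_CB^{\mathrm{op}}$ acts faithfully on $B$, and $u$ is nilpotent on $B$. So $t\otimes1-1\otimes t$ is nilpotent in $C[t]\otimes_CC[t]$. This forces $t$ to be algebraic over $C$ and, in characteristic zero, to have a single eigenvalue $t_s\in C$. The nilpotent element $J=t-t_s$ commutes with $k$. For $a\in k$, set
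\[a_s:=\sum_i\frac1{i!}\,\partial^i(a)(-J)^i,\qquad\text{so that}\qquad a=\sum_i\frac1{i!}\,(\partial^ia)_s\,J^i .\]
The map $a\mapsto a_s$ is a ring homomorphism. Since $u(b)=bJ-Jb$, formula \eqref{eq:taylor} shows that its image $k_s$ is central. As $k\subseteq k_s[J]$, the ring $B$ has finite dimension over the algebraically closed field $k_s$. Hence $C=k_s$ and $B\cong M_n(C)$.

For (b), put $J$ in Jordan form. A derivation of $M_n(C)$ is the sum of an entrywise and an inner derivation. So $\delta(t)\in C+[B,J]=C+u(B)$. There is an $H\in B$ with $[H,J]=J$, whence $JC[J]\subseteq u(B)$. The formula for $a$ now gives $C\subseteq k+u(B)$.
\end{proof}

\subsection{Twisting}

In this subsection, we construct new lattices by perturbing the action of $t$.

\begin{con}
For a lattice $X$, set $I(X):=\Diff(P,X)$. This is a $\Gamma$-module, where $\Gamma_0$ acts by left composition and $P$ by right composition. The operator $u$ and left composition with $\D(X)$ act $\Gamma$-linearly. Let $\ev\colon I(X)\to X$ be the evaluation at $1$. For every lattice $Z$ and $\Gamma$-linear $p\colon Z\to I(X)$, we have
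\begin{equation}\label{eq:ev}
\ev\circ p\in\D(Z,X)\qquad\text{and}\qquad u(\ev\circ p)=\ev\circ u\circ p .
\end{equation}
A $\Gamma$-endomorphism $\nu$ of $I(X)$ is \textbf{triangular} if there is a flag of $k$-subspaces $\bar X=F_0\supseteq\dots\supseteq F_\ell=0$ such that, modulo $\m$, it sends operators with image in $F_i$ to operators with image in $F_{i+1}$.
\end{con}

\begin{lem}\label{lem:twist}
If $\nu$ is triangular, then $u-\nu$ is surjective on $I(X)$. Its kernel $X^\nu$ is a lattice, and $\ev\colon X^\nu\to X$ is an isomorphism in $\D$. If $\nu\in\D(X)$, then this isomorphism transforms $t$ into $t+\nu$.
\end{lem}

\begin{proof}
Choose a basis of $X$ adapted to the flag. Every element of $I(X)$ is uniquely of the form $\sum\partial^ib_i$, with $b_i\in\Hom_P(P,X)=X$ tending to zero. The rule $\sigma(\partial^ib)=\partial^{i+1}b/(i+1)$ defines a $P$-linear section of $u$ which respects the flag. Then $u-\nu=u(1-\sigma\nu)$. As $\sigma\nu$ is nilpotent modulo $\m$, the map $1-\sigma\nu$ is invertible. So $u-\nu$ is surjective, and $(1-\sigma\nu)^{-1}$ maps $X=\ker u$ isomorphically onto $X^\nu$ as a $P$-module.

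The composition of this isomorphism with $\ev$ lies in $\Diff(X,X)$. Modulo $\m$, it differs from the identity by an operator sending $F_i$ to $F_{i+1}$. A geometric series inverts it in $\Diff(X,X)$. Finally, if $\nu\in\D(X)$, then $y\in X^\nu$ means that $yt=(t+\nu)y$.
\end{proof}

\section{The dichotomy}

In this section, $\X$ is a closed category of lattices. We show that $\D/\J$ is semisimple on $\X$ unless $\X$ is wild, and we deduce Theorem~\ref{thmA}.

\subsection{A wild embedding}

We write $k[\eps]=k[\eps]/(\eps^2)$, and index $2\times2$ matrices by $0$ and $1$. The operators in the next proof are of the kind used by Simson \cite{Sim02} and by Ringel and Schmidmeier \cite{RS06} for invariant subspaces of nilpotent operators.

\begin{prp}\label{prp:embed}
Let $W=X_0\oplus X_1\in\X$ have no non-zero constant summand. Suppose that $\pi\colon\D(W)\to M_2(k[\eps])$ is a ring homomorphism such that
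\begin{enumerate}
\item $\pi$ factors through some $\D_n(W)$, and $\ker\pi\subseteq\fr$,
\item $\pi$ is the identity on $k$ and sends the projector onto $X_i$ to the matrix unit $e_{ii}$,
\item $\pi(r)=\eps e_{10}$ for some $r\in\D(X_0,X_1)$.
\end{enumerate}
Then $\X$ is wild.
\end{prp}

\begin{proof}
\textbf{Construction.} Let $L=(\varphi_j\colon L_0\to L_j)_{1\le j\le5}$ be a representation of the star with five arrows. Consider the $k[z]$-module $V=V_0\oplus V_1$, where
\[V_0=L_0\otimes k[z]/(z^{11}),\qquad V_1=\bigoplus_{j=1}^5L_j\otimes k[z]/(z^{2j}).\]
Define a $k$-linear map $h\colon V_0\to V_1$ by $h(l\otimes z^{10})=\sum_j\varphi_j(l)\otimes z^j$ and $h(l\otimes z^i)=0$ for $i<10$. Set
\[F(L):=\ker\bigl(u\otimes1-1\otimes z-r\otimes h\bigr)\ \subseteq\ I(X_0)\otimes_kV_0\ \oplus\ I(X_1)\otimes_kV_1 .\]
The operators $z$ and $h$ are simultaneously strictly triangular. So Lemma~\ref{lem:twist} applies: $F(L)$ is a lattice, and after a choice of bases
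\begin{equation}\label{eq:FL}
\ev\colon F(L)\longrightarrow X_0^{\dim V_0}\oplus X_1^{\dim V_1}
\end{equation}
is an isomorphism in $\D$. In particular, $F(L)\in\X$. Being the kernel of a natural surjection between exact $k$-linear functors, $F$ is exact and $k$-linear.

\smallskip

\textbf{Recovering $z$ and $h$.} Let $\D(W)$ act through $\pi$ on the row vectors $k[\eps]^2$, with basis $c_0,c_1$. For a lattice $Z$, set
\[G(Z):=k[\eps]^2\otimes_{\D(W)}\D(Z,W).\]
It carries a left action of $k[\eps]$ and a right action of $k$, and $u$ is the difference of the two actions of $t$. The functor $G$ is contravariant, and homomorphisms of lattices respect all this structure.

Let $Z=F(L)$. A linear form $v\in V_i^*$ gives a projection $p_v\colon Z\to I(X_i)$. Set $\theta(v):=c_i\otimes(\ev\circ p_v)$. The resulting map $\theta\colon V^*\to G(Z)$ is linear for the right action of $k$. By \eqref{eq:ev} and (c),
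\begin{equation}\label{eq:theta}
u\,\theta(v)=\theta(vz)+\eps\,\theta(vh).
\end{equation}
By \eqref{eq:FL}, the map $\theta$ sends bases of $V_0^*$ and $V_1^*$ to a basis of $G(Z)$ as a left $k[\eps]$-module. By (a), $u$ is nilpotent on $G(Z)$, and \eqref{eq:taylor} holds there. So the left and right $k$-dimensions of $G(Z)$ agree, and a $u$-stable right subspace is also a left subspace. In view of \eqref{eq:theta}, $\theta$ therefore extends to a right-linear isomorphism $V^*\otimes_k k[\eps]\cong G(Z)$.

By transposition, each homomorphism $\alpha\colon F(L)\to F(L')$ yields a $k[\eps]$-linear map $g+\eps g'$ from $V[\eps]$ to $V'[\eps]$ which intertwines $z+\eps h$ and $z+\eps h'$. That is,
\begin{equation}\label{eq:intertwine}
gz=zg,\qquad gh-h'g=zg'-g'z .
\end{equation}
The assignment $\alpha\mapsto g$ is functorial.

\smallskip

\textbf{Recovering $L$.} The Jordan block sizes $2,4,6,8,10,11$ are distinct. So the diagonal components of $g$, taken modulo $z$, define maps $\bar g_j\colon L_j\to L_j'$, functorially in $g$. The operation $f\mapsto\sum_{i=0}^{10}z^ifz^{10-i}$ annihilates commutators with $z$. It transforms $h$ into the $k[z]$-linear map $H$ with $H(l\otimes1)=\sum_j\varphi_j(l)\otimes z^j$. Applied to the component $V_0\to V_1'$ of \eqref{eq:intertwine}, it gives
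\[g_{11}H=H'g_{00},\]
where $g_{ii}\colon V_i\to V_i'$ are the diagonal blocks of $g$. For $i\ne j$, every $k[z]$-linear map $k[z]/(z^{2i})\to k[z]/(z^{2j})$ sends $z^i$ into $(z^{j+1})$. Comparing the coefficients of $z^j$ in the $j$th summand therefore yields $\bar g_j\varphi_j=\varphi_j'\bar g_0$. Thus $\Psi(\alpha):=(\bar g_j)$ is a morphism $L\to L'$. We have obtained an additive functor $\Psi$ on the full image of $F$ with $\Psi F=\mathrm{id}$. In particular, $F$ reflects isomorphism classes.

Finally, let $\alpha$ be an idempotent endomorphism of $F(L)$ with $\Psi(\alpha)=0$. Then $g$ is nilpotent, so the idempotent $G(\alpha)$ vanishes. Under \eqref{eq:FL}, $\alpha$ is a matrix with entries in $\ker\pi\subseteq\fr$, and hence $\alpha=0$. It follows that $F$ preserves indecomposability.
\end{proof}

\subsection{Semisimplicity}

In this subsection, we apply Proposition~\ref{prp:embed} to any radical element outside $\J$.

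\begin{prp}\label{prp:ss}
If $\X$ is not wild, then $\D(X)/\J(X)$ is semisimple for all $X\in\X$. If $X$ has no non-zero constant summand, then $\J(X)=\fr$.
\end{prp}

\begin{proof}
By Lemma~\ref{lem:J}.(c), we may remove the constant summands of $X$. Suppose that $\J(X)\ne\fr$. Then the image $\bar\fr$ of $\fr$ in some $\D_n(X)/\J_n(X)$ is a non-zero nilpotent ideal.

Write $1=\sum e_i$ with orthogonal primitive idempotents $e_i\in\D(X)$. By Lemma~\ref{lem:simple}.(a), $t=t_s+J$ in $\D(X)/\fr$, with $t_s$ central and $J$ nilpotent. Choose a lift $\tilde t$ of $t_s$, and set
\[\nu:=\sum_ie_i\tilde te_i-t .\]
Then $\nu\equiv-J$ modulo $\fr$. The $k$-subspaces $\fr^i\bar X$ form a finite flag, and $J$ acts $k$-linearly and nilpotently on its factors. So $\nu$ is triangular. By Lemma~\ref{lem:twist}, the lattice $X^\nu$ is isomorphic to $X$ in $\D$, and hence lies in $\X$. The isomorphism respects $\J$ and reduction modulo $\m^n$. In particular, $X^\nu$ has no non-zero constant summand, since the identity of such a summand would be an idempotent in $\fr$.

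Replacing $X$ by $X^\nu$, we may thus assume that the $e_i$ commute with $t$. Then they are $\Gamma$-linear, and the $X_i:=e_iX$ are objects of $\X$. By Lemma~\ref{lem:simple}.(a), $e_i(\D(X)/\fr)e_i$ is a field, finite over $k$. So
\[\D(X_i)=k\oplus e_i\fr e_i .\]
There are indices $i,j$ with $M:=e_j(\bar\fr/\bar\fr^2)e_i\ne0$. The operator $u$ is nilpotent on $M$, and by \eqref{eq:taylor} the two actions of $k$ agree on $M/uM\neq0$. Choose a non-zero linear form on $M/uM$. It defines a $k$-bimodule map $\lambda\colon e_j\fr e_i\to k$ which vanishes on $e_j\fr^2e_i$. Pick $r$ with $\lambda(r)=1$.

Suppose first that $e_i$ and $e_j$ lie in different simple factors of $\D(X)/\fr$. Then all morphisms between $X_i$ and $X_j$ lie in $\fr$. For $W=X_i\oplus X_j$, we define
\[\pi\begin{pmatrix}a&b\\c&d\end{pmatrix}:=\begin{pmatrix}\bar a&0\\\eps\lambda(c)&\bar d\end{pmatrix},\]
where the bar denotes the residue in $k$. Otherwise $e_i$ and $e_j$ are conjugate, and we may take $i=j$. For $W=X_i\oplus X_i$, we then let $\pi$ apply the ring homomorphism $a\mapsto\bar a+\eps\lambda(a-\bar a)$ to each entry. In both cases, Proposition~\ref{prp:embed} shows that $\X$ is wild.
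\end{proof}

\subsection{Proof of the dichotomy}\label{sub:dichotomy}

It remains to see that semisimplicity leaves no room for a second parameter. Here the choice of $t\in T$ matters.

\begin{thm}\label{thm:mu}
If $\X$ is not wild, then $\mu(X)\le1$ for every indecomposable $X\in\X$. In particular, $\mu(X)\le\rk X$ for all $X\in\X$.
\end{thm}

\begin{proof}
Let $E=\End_\Gamma(X)$, a local ring. Let $M\subseteq\Ext^1_\Gamma(X,X)$ be the right $E$-submodule generated by the $\kappa_X(\partial_t)$, for $t\in T$. It is finitely generated, and we may assume $M\ne0$. By Nakayama's lemma, we can choose $t\in T$ such that
\[\kappa:=\kappa_X(\partial_t)\notin M\rad E .\]
We form $\D$ with respect to this $t$, and write $\partial=\partial_t$. Let $\partial'$ be any other partial derivative, and set $\kappa'=\kappa_X(\partial')$ and $X'=X^{\partial'}\in\X$. We have to show that $\kappa'\in k\kappa$.

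By Proposition~\ref{prp:ss}, the ring $B:=\D(X)/\J(X)=\D(X)/\fr$ is semisimple. If $s\in\D(X)$ lifts a central idempotent of $B$, then $u(s)\in\J(X)=u\J(X)$. So this idempotent lifts to $\ker u=E$. As $E$ is local, $B$ is simple.

\smallskip

\textbf{Step 1: The sequence $0\to X\overset{\iota}{\to}X'\to X\to0$ splits in $\D$.} For $b\in\D(X)$, the operator $b'(v,w):=(bv,[\partial',b]v+bw)$ lies in $\D(X')$ and satisfies $b'\iota=\iota b$. Therefore $\{b\mid\iota b\in\J\}$ is a two-sided ideal of $\D(X)$ containing $\J(X)$. It equals $\J(X)$ or $\D(X)$.

In the first case, $\iota$ has a left inverse modulo $\J$, because $\D(X\oplus X')/\J$ is semisimple. Since $\J(X)$ is the Jacobson radical of $\D(X)$, it has a left inverse in $\D$.

In the second case, $\iota=u(s)$ for some $s\in\D(X,X')$. Then $s=\iota\partial+a$ with $a$ linear over $P$, and the $\Gamma_0$-linearity of $s$ says that $\iota_*\kappa=0$ in $\Ext^1_\Gamma(X,X')$. By the long exact sequence, $\kappa=\kappa'f$ for some $f\in E$. By the choice of $t$, the element $f$ is a unit. So our sequence is a pullback of the one with class $\kappa$, which is split in $\D$ by $v\mapsto(v,\partial v)$.

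\smallskip

\textbf{Step 2: Conclusion.} A section in $\D$ has the form $v\mapsto(v,sv)$ with $s\in\Diff(X,X)$. Its $\Gamma_0$-linearity means that $\nabla:=\partial'-s$ commutes with $\Gamma_0$. Hence $\delta:=[\nabla,-]$ is a derivation of $\D(X)$, with $\delta(t)=-u(s)$. It induces a derivation of $\D_1(X)$. In characteristic zero, derivations preserve the largest nilpotent ideal. So $\delta$ descends to $B$.

By Lemma~\ref{lem:simple}.(b) and $\J(X)=u\J(X)$, there are $a\in k$ and $b\in\D(X)$ with $u(s)=a+u(b)$. Then $s-b=a\partial+s_0$ with $s_0$ linear over $P$. Thus $\nabla+b=\partial'-a\partial-s_0$ commutes with $\Gamma_0$. This means that $\kappa'=a\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{lem:wild-families}, (1) implies (2) and (3). By Lemma~\ref{lem:effective} and Theorem~\ref{thm:mu}, each of (2) and (3) implies (1).
\end{proof}

If all indecomposables of $\X$ occur in countably many families over curves, then each of them is defined over a field of transcendence degree at most one over a suitable $k_0$. By Lemma~\ref{lem:effective}, $\X$ is then tame in our sense. This applies to the tame cases in Theorem~\ref{thmC}.

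\section{Cohen--Macaulay modules}

In this section, $k=\CC$ and $R$ is a complete Cohen--Macaulay local $k$-algebra of dimension $d$ with residue field $k$. By Theorem~\ref{thm:mu}, it suffices for wildness to find objects with unbounded ratio $\mu/\rk$. A \emph{generic} element of a vector space defined over $k_0$ is one whose coordinates are distinct elements of $T$.

\subsection{Gorenstein rings}

In this subsection, $R$ is Gorenstein and singular. We work in the stable category of $\MCM(R)$, which we identify with the singularity category.

\begin{lem}\label{lem:count}
Let $X,Y\in\MCM(R)$ be free on the punctured spectrum. Let $c$ be the sum of the dimensions of the images of $\End(X)$ and $\End(Y)$ in $\End_k(\Ext^1(X,Y))$. Then the generic extension $Z$ of $X^m$ by $Y^m$ satisfies
\[\mu(Z)\ge m^2\bigl(\dim\Ext^1(X,Y)-\dim\underline{\Hom}(Y,X)-c\bigr).\]
\end{lem}

\begin{proof}
Let $Y^m\overset{i}{\to}Z\overset{p}{\to}X^m\overset{\xi}{\to}Y^m[1]$ be the corresponding triangle. Let $\partial$ range over the span of the partial derivatives with respect to the coordinates of $\xi$. Then $\eta=\partial\xi$ ranges over $\Ext^1(X^m,Y^m)$, and $\kappa_Z(\partial)=i\eta p$. If this vanishes, then $i\eta=\alpha\xi$ for some $\alpha\in\underline{\Hom}(Y^m,Z)$, with shifts omitted. Consider the linear map $(\eta,\alpha)\mapsto p\alpha\in\underline{\Hom}(Y^m,X^m)$ on the space of such pairs. On its kernel, $\alpha$ factors through $i$, and hence $\eta\in\End(Y^m)\xi+\xi\End(X^m)$. This space has dimension at most $cm^2$.
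\end{proof}

Let $b_n$ be the Betti numbers of $k$, and $S^n=\widehat{\Ext}{}^n_R(k,k)$. We recall two standard facts, see \cite{AV07} and \cite[\S7.1]{Avr98}. For large $n$,
\[\dim S^n=b_n\qquad\text{and}\qquad\dim S^{-n}=b_{n+d-1}.\]
If $R$ has embedding dimension $e$ and $\epsilon$ minimal relations, then
\begin{equation}\label{eq:poincare}
\sum_nb_nq^n=\frac{(1+q)^e}{(1-q^2)^\epsilon}\,Q(q),
\end{equation}
where $Q$ has non-negative coefficients and $Q(0)=1$. For complete intersections, $Q=1$.

\begin{prp}\label{prp:gor}
If $d\ge3$ and $R$ is not a hypersurface, then $\MCM(R)$ is wild.
\end{prp}

\begin{proof}
Let $X$ and $Y$ represent $k$ and $k[-n-1]$, for large $n$. Then $\Ext^1(X,Y)=S^{-n}$ and $\underline{\Hom}(Y,X)=S^{n+1}$. By Lemma~\ref{lem:count}, it suffices to show that $b_{n+d-1}-b_{n+1}>c$.

If $\epsilon\ge3$, then $b_{n+1}-b_n$ tends to infinity by \eqref{eq:poincare}, whereas $c\le2\dim S^0$. As $d\geq3$, the inequality follows.

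If $\epsilon=2$, then $R$ is a complete intersection of codimension two, and $b_{n+d-1}-b_{n+1}=(d-2)2^d\ge8$. We show that $c=2$, compare \cite{AV07}. The cohomology operators $\chi_1,\chi_2$ are central in $S$. The subalgebra $U=\Ext_R(k,k)$ of $S$ is free over $k[\chi_1,\chi_2]$, and it agrees with $S$ in large degrees. For $a\in S^0$ and large $\ell$, we thus have $\chi_i^\ell a\in U$. Since $\chi_1^\ell,\chi_2^\ell$ is a regular sequence on $U$, there is a scalar $a_0\in U^0$ with $\chi_1^\ell(a-a_0)=0$. By Tate duality, $S^{-n}=\chi_1^\ell S^{-n-2\ell}$. So $a$ acts on $S^{-n}$ as $a_0$, from either side.
\end{proof}

\begin{cor}\label{cor:N}
For every $N\ge2$, the category $\Mor^{\mathrm m}_{N-2}(\MCM(R))$, whose stable category is the $N$-singularity category of $R$, is either tame or wild. It is wild if $N\ge3$ and $R$ is not a hypersurface.
\end{cor}

\begin{proof}
The first claim follows from Theorem~\ref{thmA} and Example~\ref{exa:closed}. For the second, let $X$ and $Y$ represent $k$ and $k[n-1]$. Consider the chain $0\to\dots\to0\to Y^m\to Z$ given by the generic extension $\xi$ of $X^m$ by $Y^m$. If $\kappa(\partial)$ vanishes for this chain, then some $\partial+a$ commutes with $R$ over $k_0$ and preserves $Y^m$. This forces $\partial\xi\in\End(Y^m)\xi+\xi\End(X^m)$. So $\mu\ge m^2(b_n-2\dim S^0)$, and $b_n$ is unbounded by \eqref{eq:poincare}.
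\end{proof}

\subsection{Non-isolated singularities}

We distinguish modules by their non-free loci, using a pushout as in Takahashi's work \cite{Tak09}.

\begin{prp}\label{prp:noniso}
If the singular locus of $R$ has dimension at least two, then $\MCM(R)$ is wild.
\end{prp}

\begin{proof}
Choose a prime $\fq$ in the singular locus with $\dim R/\fq=2$, and let $y_1,y_2\in R$ be parameters of $R/\fq$. A high syzygy $X$ of $R/\fq$ lies in $\MCM(R)$ and is non-free at all primes $\fp\supseteq\fq$. Let $\xi\in\Ext^1(X,Y)$ be the class of a free cover with kernel $Y$. For $c\in k^n$, set $f_c=y_2-\sum_{i=1}^nc_iy_1^i$, and let $Z_c$ be the extension with class $f_c\xi$. This is a family of dimension $n$ whose rank does not depend on $n$.

Let $\fp\supseteq\fq$, with residue field $K$. If $f_c\notin\fp$, then $Z_c$ is free at $\fp$. If $f_c\in\fp$, then the connecting map $\Tor_1(X,K)\to Y\otimes K$ vanishes. So $\Tor_1(Z_c,K)\ne0$, and $Z_c$ is not free at $\fp$. Hence the isomorphism class of $Z_c$ determines $V(\fq,f_c)$. The image of this set in $\Spec k[[y_1,y_2]]$ determines $c$. For large $n$, condition (3) of Theorem~\ref{thmA} holds.
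\end{proof}

\subsection{Normal surfaces}

Let $R$ be normal of dimension two. It is the completion of an analytic germ, whose link $M$ is a closed orientable irreducible $3$-manifold \cite{Neu81}. We use two known results. If $\pi_1(M)$ is virtually solvable, then $R$ is log canonical, see \cite{Wag72} and \cite[\S9]{Kaw88}. Otherwise, $\pi_1(M)$ has subgroups of finite index with arbitrarily large first Betti number, see \cite{AFW15}.

\begin{prp}\label{prp:surf}
If $R$ is not log canonical, then $\mu/\rk$ is unbounded on $\MCM(R)$. In particular, $\MCM(R)$ is wild.
\end{prp}

\begin{proof}
There is a finite normal Galois cover $\Spec\tilde R\to\Spec R$, \'etale over the punctured spectrum, whose link has $b_1\ge6$. Let $Y\to\Spec\tilde R$ be a log resolution, with reduced exceptional curve $E$, and set $U=Y\setminus E$. The Betti number equals $b_1(E)\le2h^1(\OO_E)$, so $h^1(\OO_E)\ge3$. Since $H^1(\OO_Y)\to H^1(\OO_E)$ is surjective, there are $w_1,w_2,w_3\in H^1(\OO_Y)$ which are linearly independent on $E$. Let all this be defined over $k_0$. Consider the extension
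\[0\longrightarrow\OO_Y^m\overset{i}{\longrightarrow}V\overset{p}{\longrightarrow}\OO_Y^m\longrightarrow0\]
with class $\xi=\sum A_j\otimes w_j$, for a generic triple of $m\times m$ matrices $A_j$. Then $X:=H^0(U,V)$ lies in $\MCM(R)$, and its rank is proportional to $m$.

Let $\partial$ be a linear combination of the partial derivatives with respect to the entries of the $A_j$, and suppose that $\kappa_X(\partial)=0$. The pullback of $X$ to $U$ is the direct sum of the Galois conjugates of $V|_U$. So the class $i(\partial\xi)p\in\Ext^1(V,V)$ vanishes on $U$. By Grauert--Riemenschneider vanishing and duality, $H^1_E(\OO_Y)=0$, and hence $H^1_E(V^\vee\otimes V)=0$. So the class vanishes on $Y$, and therefore on $E$.

On $E$, we have $H^0(\OO_E)=k$. Since $A_1$ is invertible, every map $\OO_E^m\to V|_E$ factors through $i$. As in Lemma~\ref{lem:count}, it follows that $\partial A_j=aA_j+A_jb$ for all $j$, with $a,b\in M_m(k)$. Thus $\mu(X)\ge3m^2-2m^2=m^2$.
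\end{proof}

\subsection{Hypersurfaces}

For a hypersurface $f=0$, we describe modules by matrix factorizations $(Z,\delta)$, where $\delta$ is odd and $\delta^2=f$. The class $\kappa(\partial)$ vanishes if and only if $\partial\delta$ is null-homotopic. The rank of a module and the size of its minimal factorization are comparable up to constants.

\begin{lem}\label{lem:cubic}
If $f\in(x_1,\dots,x_n)^3$ is non-zero and $n\ge4$, then $\mu/\rk$ is unbounded on the matrix factorizations of $f$.
\end{lem}

\begin{proof}
Write $f=\sum x_if_i$ and $f_i=\sum f_{ij}x_j$, where the $f_{ij}$ vanish at the origin. Let $K$ be the Koszul factorization on the exterior algebra with generators $e_1,\dots,e_n$. Its differential is $\delta=\sum(x_i\iota_i+f_ie_i)$, where $\iota_i$ denotes contraction. Give $x_i$, $\iota_i$ and $e_i$ the weights $2$, $1$ and $-1$. Then $\delta$ has weights at least $3$. Its part $\delta_3$ of weight $3$ is the Koszul factorization of the cubic part of $f$. The map $(\End(K),[\delta_3,-])\to\Hom(K,k)$ is a quasi-isomorphism, see \cite{Dyc11}. So the cohomology is $\bigwedge^pk^n$ in weight $p$, for $0\le p\le n$, and zero in other weights.

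The operators $\bar\iota_i=\iota_i-\sum_jf_{ij}e_j$ are cycles for $\delta$ of weights at least $1$. For $|I|=3$, let $\bar\iota_I$ be their products, and set $\xi=\sum_IA_I\otimes\bar\iota_I$ with generic $m\times m$ matrices $A_I$. Consider $Z=K^m\oplus K^m$ with differential $D=\left(\begin{smallmatrix}\delta&0\\\xi&\delta\end{smallmatrix}\right)$, and let $D_3$ be its part of weight $3$. The complex $(\End(Z),[D_3,-])$ is filtered by copies of $\End(K)$, so it has no cohomology in negative weights.

Suppose that $\partial D=[D,\alpha]$. If the lowest weight of $\alpha$ is negative, then the corresponding part is a cycle for $D_3$, hence a boundary. Subtracting a boundary for $D$ removes it. So we may assume that $\alpha$ has weights at least $0$. Its part $\alpha_0=\left(\begin{smallmatrix}a&\beta\\c&b\end{smallmatrix}\right)$ of weight zero satisfies $\partial D_3=[D_3,\alpha_0]$.

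The upper right entry shows that $\beta$ is a cycle, with class $\bar\beta\in M_m(k)$. The upper left entry gives $\bar\beta A_I=0$, so $\bar\beta=0$. After subtracting a boundary, $\beta=0$. Then $a$ and $b$ are cycles, with classes $\bar a,\bar b\in M_m(k)$. The lower left entry gives $\partial A_I=A_I\bar a-\bar bA_I$ for all $I$. Hence $\mu\ge\bigl(\binom n3-2\bigr)m^2\ge2m^2$.
\end{proof}

\begin{prp}\label{prp:hyp}
Let $R$ be an isolated hypersurface singularity of dimension at least two, neither simple nor of type $T_{pqr}$. Then $\MCM(R)$ is wild.
\end{prp}

\begin{proof}
By the splitting lemma, $R$ is defined by $g+z_1^2+\dots+z_s^2$, where $g$ is an isolated singularity either of order at least three in at least four variables, or in exactly three variables. In the second case, $g$ defines a normal surface. It is not log canonical, since the log canonical isolated hypersurfaces in three variables are the simple ones and the $T_{pqr}$, see \cite{DGK03}. By Lemma~\ref{lem:cubic} and Proposition~\ref{prp:surf}, $\mu/\rk$ is unbounded for $g$ in both cases.

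Following Kn\"orrer \cite{Kno87}, tensor a factorization $(Z,\delta)$ of $g$ with a fixed non-trivial linear factorization of $\sum z_i^2$. This multiplies the size by a constant. Setting $z=0$ recovers $Z$ as a direct summand, so a null-homotopy of $\partial\delta$ on the tensor product yields one on $Z$. Hence $\mu$ does not decrease, and Theorem~\ref{thm:mu} applies.
\end{proof}

This proves Theorem~\ref{thmB}. A Gorenstein isolated surface singularity is normal, and it is log canonical exactly if it is simple, simple elliptic or a cusp. So Theorem~\ref{thmC} follows from parts (a), (b) and (d) of Theorem~\ref{thmB} and the known cases recalled in the introduction.

\end{document}
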